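\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[enumerate,1]{label=\textnormal{(\roman*)},leftmargin=*}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\Mass}{\mathbf M}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bb}{\mathbf b}
\newcommand{\bh}{\mathbf h}
\newcommand{\bw}{\mathbf w}
\newcommand{\bA}{\mathbf A}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
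\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}

\title[Curvature estimates in codimension two]{Sharp curvature estimates for minimal connections and area-minimizing currents of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge4$. We prove that the second fundamental form of every
area-minimizing integral current of codimension two in a ball of $\R^n$
satisfies the interior estimate $\int\min\{|\II|,t\}^2\le C\log t$, where
$C$ depends only on $n$ and the mass. The logarithm is optimal. In
particular, the curvature is bounded a priori in $L^p$ for every $p<2$,
whatever the multiplicity and branching. The result applies to the minimal
connections of the relaxed Dirichlet energy in all higher dimensions.
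The proof writes the current as the zero set of a Lipschitz complex
function, shows that Gaussian averaging of this function dissipates energy,
and compares the current with the zero sets of a random field. It uses
neither multivalued functions nor center manifolds, and it also gives a
short proof of Almgren's dimension bound in codimension two.
\end{abstract}

\subjclass[2020]{Primary 49Q15; Secondary 49Q05, 58E20}
\keywords{Area-minimizing currents, minimal connections, curvature
estimates, relaxed Dirichlet energy, branch points}
\maketitle

\section{Introduction}\label{sec:intro}

A minimal connection for a map into $\mathbb S^2$ is a mass-minimizing
current of codimension two. In three dimensions it consists of straight
segments. In higher dimensions it can bend and branch, and its sheets can
collapse onto one another. We show that its curvature nevertheless obeys a
sharp integral estimate in terms of the mass alone. The estimate holds for
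every area-minimizing integral current of codimension two in Euclidean space.

\subsection{From minimal connections to curvature estimates}

Brezis--Coron--Lieb \cite{BCL} introduced the minimal connection between
the point defects of a map $u\in H^1(B^3,\mathbb S^2)$.
Bethuel--Brezis--Coron \cite{BBC} showed that its length $L(u)$ enters the
relaxed energy
\[
 \int|\nabla u|^2\,dx+8\pi L(u).
\]
The regularity theorems of Hardt--Lin--Poon \cite{HLP} and
Dai--Wang--Wang \cite{DWW} treat axially symmetric minimizers, for which
the connection lies on a fixed line. On a domain in $\R^n$, the connection
is an integer rectifiable $(n-2)$-current of least mass spanning the
topological singularities of $u$ \cite{GMS,Pakzad}. Away from those
singularities it is an area-minimizing cycle. For $n\ge4$, its regularity
is therefore a problem about minimal surfaces of higher codimension.

For minimizing hypersurfaces, the stability inequality bounds
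$\int|\II|^2$ by the area. This bound underlies the estimates of
Schoen--Simon--Yau \cite{SSY} and Schoen--Simon \cite{SS}; see \cite{CN,NV}
for the optimal higher integrability. In higher codimension, Almgren
\cite{Almgren} proved that the singular set of a minimizing $m$-current
has dimension at most $m-2$. De Lellis--Spadaro \cite{DS} gave a new proof,
and the singular set is now known to be rectifiable \cite{DMS,KW}.
Menne \cite{Menne} proved second-order rectifiability for integral
varifolds of locally bounded first variation. None of these
higher-codimension results bounds an integral of the curvature. To our
knowledge, even the local integrability of $|\II|$ was unknown.

Two difficulties are already present in codimension two. The stability
inequality no longer controls $|\II|^2$. Moreover, the hypersurface
estimate is false. Consider the smooth complex curves
\begin{equation}\label{eq:example}
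 \Sigma_N=\{(z_1,z_2)\in\C^2:z_2^2=4^{-N}(z_1^N-2^{-N})\}.
\end{equation}
They are area-minimizing. Their areas in $B_2$ are at most
$8\pi+2\pi N2^{-N}$, as one sees by adding the areas of the two coordinate
projections. Put $\varepsilon_N=2N8^{-N}$. After dilation by
$\varepsilon_N^{-1}$ about any of the $N$ points where $z_2=0$, the curves
converge smoothly to a parabola. Thus $B_1$ contains $N$ disjoint balls of
radius $\varepsilon_N$ on which $|\II|\simeq\varepsilon_N^{-1}$, and the
total curvature is unbounded. Our theorem says that this is the worst
possible behavior.

\subsection{Main theorems}

Let $n\ge4$ and $m=n-2$. An integer rectifiable $m$-current $T$ of finite
mass and without boundary in an open set $U\subset\R^n$ is
\emph{area-minimizing} if $\Mass(T)\le\Mass(T+T')$ for every integer
rectifiable cycle $T'$ with compact support in $U$. Write $\mu=\|T\|$ and
let $\Sigma$ be the support. Let $\Reg(T)$ be the set of points near which
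$\Sigma$ is a smooth embedded $m$-manifold, with second fundamental form
$\II$, and put $\Sing(T)=\Sigma\setminus\Reg(T)$. For $\mu$-almost every
$x$, let $P(x)$ be the orthogonal projection onto the tangent plane, and
let $\omega(x)$ be the unit normal two-form dual to the orientation.
Set $\nabla^\top=P\nabla$.

\begin{theorem}[Curvature estimate]\label{thm:curvature}
Let $T$ be an area-minimizing $(n-2)$-current in $B_2\subset\R^n$ with
$\Mass(T)\le\Lambda$. Then
\begin{equation}\label{eq:main}
 \int_{B_1\cap\Reg(T)}\min\{|\II|,t\}^2\,d\mu\le C(n,\Lambda)\log t
 \qquad\text{for all }t\ge2.
\end{equation}
Consequently,
\[
 \int_{B_1\cap\Reg(T)}|\II|^p\,d\mu\le C(n,\Lambda,p)
 \qquad\text{for }1\le p<2.
\]
Moreover, the singular set carries no distributional curvature:
\begin{equation}\label{eq:hutchinson}
 \int_{\Reg(T)}\nabla^\top\bigl[\varphi(x,P(x))\bigr]\,d\mu=0
 \qquad\text{for all }\varphi\in C^1_c(B_1\times\R^{n\times n}).
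\end{equation}
\end{theorem}

Identity \eqref{eq:hutchinson} says that $T$ defines a curvature varifold
in the sense of Hutchinson \cite{Hutchinson}. For a smooth minimizing
surface in $\R^4$, estimate \eqref{eq:main} bounds the total curvature by
the logarithm of the maximal curvature. The theorem follows from a bound on
the oscillation of the tangent plane, which compares different sheets as
well as nearby points of one sheet.

\begin{theorem}[Tilt estimate]\label{thm:tilt}
Under the same assumptions, for $0<r\le1/2$,
\begin{equation}\label{eq:tilt}
 r^{-m}\iint_{\{x,y\in B_1,\ |x-y|<r\}}|\omega(x)-\omega(y)|^2\,d\mu(x)\,d\mu(y)
 \le C(n,\Lambda)\,r^2\log\frac1r .
\end{equation}
\end{theorem}

Both estimates are sharp in every dimension. Take $\Sigma_N\times\R^{n-4}$
with $t=\varepsilon_N^{-1}$ and $r=\varepsilon_N$, and note that
$N\simeq\log t$. The same examples show that there is no a priori bound
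for $p=2$.

\begin{corollary}\label{cor:main}
Let $T$ be as in Theorem~\ref{thm:curvature}.
\begin{enumerate}
\item If $T_j\to T$, where the $T_j$ are area-minimizing in $B_2$ with
bounded masses, then for $1\le p<2$ and $\zeta\in C_c(B_1)$,
\[
 \int_{\Reg(T_j)}\zeta|\II_j|^p\,d\|T_j\|\longrightarrow
 \int_{\Reg(T)}\zeta|\II|^p\,d\|T\|.
\]
\item $\dim_{\HH}\Sing(T)\le m-2$.
\end{enumerate}
\end{corollary}

Part (i) allows limits of any multiplicity. Part (ii) is Almgren's theorem
in codimension two; only its proof is new. Our results do not decide
whether an individual current has locally square-integrable curvature, or
whether $\HH^{m-2}(\Sing(T))$ is locally finite. The method does not cover
codimension three or higher.

\subsection{Proof strategy and relation to earlier methods}

We first write $\Sigma$ as the zero set of a complex function $\Psi$. The
logarithm of its modulus is the Newtonian potential of $2\pi\mu$, and its
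phase is given by the Biot--Savart law. For a complex hypersurface, this is
Lelong's representation of a defining function \cite{Lelong}. The phase is
a circle-valued map with prescribed Jacobian, as in \cite{ABO}.

The Gaussian translates of $\Psi$ at scale $\sqrt\sigma$ define a map into
an infinite-dimensional complex projective space. As $\sigma\downarrow0$,
its Dirichlet energy density converges to $2\pi\mu$. The central identity is
\[
 \partial_\sigma e=\dv Y-2\DD+O(1),\qquad \DD\ge0,
\]
where $e$ is that density. The dissipation $\DD$ is a variance, and it
controls the change of the tangent plane from one scale to the next.

Minimality limits how much energy can be dissipated, because the energy
dominates the mean area of the preimages of hyperplanes. This is the coarea
principle that Almgren--Browder--Lieb \cite{ABL} used for minimal
connections. We apply it in the form used for zeros of random sections
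\cite{SZ}. Related averaging arguments appear in \cite{LS,Micallef} for
stable currents and surfaces, and in \cite{GGZ} for harmonic maps into
projective space. Our competitors are finite deformations and may change
the topology.

To fix the boundary, we let $\sigma$ depend on the point. Stationarity
shows that $\nabla\Psi/\Psi$ is a superposition of isotropic vectors. As a
result, each localization error is either logarithmic or quadratic in the
tilt, and three iterations prove Theorem~\ref{thm:tilt}. The mollified
tangent projection is harmonic on $\Sigma$ up to a quadratic error.
The truncation method of Boccardo--Gallou\"et \cite{BG} then gives
Theorem~\ref{thm:curvature}.

Section~\ref{sec:average} constructs $\Psi$ and proves the dissipation
identity. Section~\ref{sec:comparison} contains the area comparison, and
Section~\ref{sec:tilt} proves the tilt estimate. Section~\ref{sec:curvature}
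derives the remaining results.

\section{A defining function and its Gaussian averages}\label{sec:average}

By scaling and a finite covering, we may assume that $T$ is minimizing in
$B_{10}$ with $\Mass(T)\le\Lambda$. For the same reason, an estimate proved
on $B_1$ for all such currents holds on $B_8$ with a larger constant.
Constants $c,C>0$ depend only on $n$ and $\Lambda$. Repeated indices are
summed. On $\C^n$, the product $v\cdot v'=v_kv'_k$ is \emph{bilinear}.
For a two-form, $|F|^2=\sum_{k<l}F_{kl}^2$. We identify currents with forms
by Hodge duality, so that $T=\omega\mu$ and $d(\omega\mu)=0$.

We use the following standard facts \cite{Simon}. The current is stationary:
\begin{equation}\label{eq:stationary}
 \int P:\nabla V\,d\mu=0\qquad\text{for }V\in C^1_c(B_{10},\R^n).
\end{equation}
The ratio $r^{-m}\mu(B_r(x))$ is nondecreasing. If $\alpha_m$ is the volume
of the unit $m$-ball, then
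\begin{equation}\label{eq:ahlfors}
 \alpha_mr^m\le\mu(B_r(x))\le Cr^m\qquad(x\in\Sigma\cap B_9,\ r\le1).
\end{equation}
Put $\delta(x)=\min\{\dist(x,\Sigma),1/2\}$. A covering argument gives
\begin{equation}\label{eq:volume}
 |\{\delta<t\}\cap B_r(x)|\le Ct^2r^m\qquad(x\in B_6,\ t\le r\le1).
\end{equation}
In particular, $1/\delta\in L^1(B_6)$.

\subsection{The defining function}

\begin{lemma}[Defining function]\label{lem:psi}
There is a function $\Psi:\R^n\to\C$, supported in $\overline{B_6}$, with
Lipschitz constant at most $C$, which is smooth and nonzero on
$B_6\setminus\Sigma$. The quantities $w=|\Psi|^2$ and $b=\nabla\Psi/\Psi$
have the following properties.
\begin{enumerate}
\item In $B_5$ one has $w=e^{2h}$ and $b=\nabla h+iA$, where
\[
 \Delta h=2\pi\mu,\quad \dv A=0,\quad dA=2\pi\omega\mu,\quad
 |b|+\delta|\nabla b|\le C/\delta .
\]
\item For $0<t\le1$ there is a function $h_t\ge C\log t-C$ on $\R^n$ with
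$|\nabla h_t|\le C/t$ and $w\le e^{2h_t}$, such that in $B_5$
\[
 \min\{1,\delta/t\}^{C}\le we^{-2h_t}\le C\min\{1,\delta/t\}^2 .
\]
\item The field $wb=\overline\Psi\nabla\Psi$ is Lipschitz, and
$\dv(wb)=w(|b|^2+b\cdot b)+R$, where $|R|\le C$ and $R=0$ in $B_5$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: the potentials.}
Let $\Gamma<0$ be the fundamental solution of $\Delta$. Choose a cutoff
$\chi\in C_c^\infty(B_8)$ equal to one on $B_7$, and set
\[
 h=2\pi\Gamma*(\chi\mu),\qquad A^0_l=2\pi\,\partial_k\Gamma*(\chi\omega_{kl}\mu).
\]
Then $\dv A^0=0$. Since $d(\omega\mu)=0$, the closed form
$2\pi\omega\mu-dA^0$ is given in $B_7$ by convolving $\nabla\Gamma$ with
$d\chi\wedge\omega\mu$. It is therefore smooth there, with interior bounds
on all derivatives. On $B_6$ it equals $dA^1$, where $\dv A^1=0$ and
$\|A^1\|_{C^1}\le C$. Put $A=A^0+A^1$. The upper bound in
\eqref{eq:ahlfors} gives the estimates in (i) for $\nabla h+iA$ on $B_6$.

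\step{Step 2: the modulus.}
Define $h_t$ as $h$, with $|y-z|$ replaced by $\max\{|y-z|,t\}$ in the
kernel. Then $h\le h_t\le0$, and \eqref{eq:ahlfors} gives the stated bounds
on $h_t$ and $\nabla h_t$. Since $n\alpha_n=2\pi\alpha_m$,
\[
 h_t(y)-h(y)=\frac1{\alpha_m}\int_0^t\frac{\mu(B_s(y))}{s^{m}}\,\frac{ds}s
 \qquad(y\in B_6).
\]
The integrand vanishes for $s\le\delta(y)$. If $\delta(y)<1/2$ and
$s>\delta(y)$, then
\[
 \alpha_m(s-\delta(y))^m\le\mu(B_s(y))\le Cs^m.
\]
Thus $\log(t/\delta)-C\le h_t-h\le C\log(t/\delta)$ for $t\ge\delta$; this
is also clear when $\delta=1/2$. Taking $t=1$ gives $e^h\le C\delta$ on $B_6$.

\step{Step 3: the phase.}
By the cone construction, $T=dS$ in $B_6$ for an integer rectifiable
$(n-1)$-current $S$ of finite mass. The closed one-form $A-2\pi S$ is the
derivative of a function $\vartheta\in BV(B_6)$. This derivative has no
Cantor part, and the jumps of $\vartheta$ lie in $2\pi\mathbb Z$. The chain
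rule gives $\nabla e^{i\vartheta}=iAe^{i\vartheta}$.

Set $\Psi=\chi_1e^{h+i\vartheta}$, where $0\le\chi_1\le1$ is smooth, equals
one on $B_5$, and is positive exactly on $B_6$. Both $\Psi$ and $wb$ tend to
zero at $\Sigma$ and have bounded gradients off $\Sigma$. Hence they are
Lipschitz. Differentiation off $\Sigma$ gives (iii), with
$R=e^{2h}(\chi_1\Delta\chi_1-|\nabla\chi_1|^2)$.
\end{proof}

Write $\omega=n_1\wedge n_2$ with $n_1,n_2$ orthonormal, and put
$\nu=n_1+in_2$. This vector is defined up to a unit complex factor, and
\[
 \nu\cdot\nu=0,\qquad \bar\nu_k\nu_l=\delta_{kl}-P_{kl}+i\omega_{kl}.
\]
For a constant unit simple two-form $\omega_0$, set
\[
 \KK(y)=1+\int_{B_8}\frac{|\omega(z)-\omega_0|^2}{|y-z|^{n-1}}\,d\mu(z).
\]

\begin{lemma}[Isotropic representation]\label{lem:null}
For $y,y'\in B_5\setminus\Sigma$,
\begin{gather}
 \Bigl|b(y)-2\pi\int\chi(z)\,\bigl(\bar\nu(z)\cdot\nabla\Gamma(y-z)\bigr)\,
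 \nu(z)\,d\mu(z)\Bigr|\le C,\label{eq:representation}\\
 |b(y)\cdot b(y')|\le C\Bigl(\frac{\KK(y)}{\delta(y')}
 +\frac{\KK(y')}{\delta(y)}\Bigr).\label{eq:bilinear}
\end{gather}
\end{lemma}

\begin{proof}
By construction,
\[
 b_l(y)=2\pi\int\chi\,(\delta_{kl}+i\omega_{kl})\,\partial_k\Gamma(y-z)\,d\mu(z)+iA^1_l(y).
\]
Stationarity gives
$\int\chi P\nabla\Gamma(y-z)\,d\mu=\int\Gamma(y-z)P\nabla\chi\,d\mu=O(1)$.
This proves \eqref{eq:representation}.

For two points $z,z'$, choose the phases so that
$|\nu-\nu'|\le C|\omega-\omega'|$. Since
$2\nu\cdot\nu'=-(\nu-\nu')\cdot(\nu-\nu')$, we have
\[
 |\nu\cdot\nu'|\le C|\omega-\omega_0|^2+C|\omega'-\omega_0|^2 .
\]
Insert this in the product of the two representations, and use
$\int_{B_8}|y-z|^{1-n}d\mu\le C/\delta(y)$.
\end{proof}

\subsection{Gaussian averages and the dissipation identity}

Assume that $x\in B_4$ and $0<\sigma\le1/16$, and write
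\[
 \ell=\sqrt\sigma,\qquad D=\delta(x)+\ell .
\]
Let $G_\sigma$ be the heat kernel of $e^{\sigma\Delta}$. Define
\[
 \bw=e^{2\bh}=G_\sigma*w,\qquad
 p(dy)=\frac{G_\sigma(x-y)\,w(y)}{\bw(x)}\,dy .
\]
Angle brackets denote integration against the probability measure $p$. Set
\[
 \bb=\av b=\nabla\bh+i\bA,\quad \beta=b-\bb,\quad
 \mathsf S_{jk}=\av{\beta_j\bar\beta_k},\quad e=\av{|\beta|^2},\quad
 q=\dv\bb-e,\quad F=d\bA .
\]
Apart from $\beta$, these are smooth functions of $(x,\sigma)$. Their
spatial derivatives are always taken at fixed $\sigma$.

\begin{lemma}[Bounds for the weight]\label{lem:weight}
One has
\begin{align}
 p(dy)&\le C\min\{1,\delta(y)/D\}^2\,G_{2\sigma}(x-y)\,dy
 &&\text{on }B_5,\label{eq:p-upper}\\
 p(dy)&\ge c\min\{1,\delta(y)/D\}^C\,\ell^{-n}\,dy
 &&\text{on }B_{4\ell}(x),\label{eq:p-lower}
\end{align}
and
\begin{equation}\label{eq:tail}
 \int_{\R^n\setminus B_5}(1+|b|^2)\Bigl(1+\frac{|y-x|^2}\sigma\Bigr)p(dy)
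 +\frac{|G_\sigma*R|}{\bw}\le C\sigma^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:moments}
 \Bigl\langle|b|^a\Bigl(1+\frac{|y-x|^2}\sigma\Bigr)\Bigr\rangle\le CD^{-a}
 \quad(a=0,1,2),\qquad e\le C\sigma D^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:volume}, $\delta\ge cD$ on at least half of $B_\ell(x)$.
Also $|h_D(y)-h_D(x)|\le C|y-x|/\ell$. Lemma~\ref{lem:psi}(ii) therefore
gives
\[
 c\sigma^C\le ce^{2h_D(x)}\le\bw(x)\le Ce^{2h_D(x)},
\]
and then \eqref{eq:p-upper} and \eqref{eq:p-lower}. The functions $w$,
$w|b|^2$, and $R$ are bounded, and the Gaussian is exponentially small
outside $B_5$. This gives \eqref{eq:tail}.

The first bound in \eqref{eq:moments} follows from $|b|\le C/\delta$,
\eqref{eq:p-upper}, and \eqref{eq:tail}. It implies the second when
$\delta(x)\le\ell$. Otherwise use $e\le\av{|b-b(x)|^2}$. On
$B_{\delta(x)/2}(x)$ one has $|b-b(x)|\le C|y-x|D^{-2}$. Outside that ball,
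the first bound gives a contribution at most $CD^{-2}\sigma\delta(x)^{-2}$.
\end{proof}

Define a real quadratic map $\QQ:\C^n\to\C\oplus\Lambda^2\R^n$ by
\[
 \QQ(v)=(v\cdot v,\ 2\re v\wedge\im v).
\]
Lagrange's identity gives $|\QQ(v)|=|v|^2$. Hence the \emph{dissipation}
\begin{equation}\label{eq:dissipation}
 \DD=e^2-|\av{\QQ(\beta)}|^2
\end{equation}
is nonnegative.

\begin{lemma}[Dissipation identity]\label{lem:evolution}
One has
\begin{equation}\label{eq:q-F}
 q=\av{\beta\cdot\beta}+O(\sigma^2),\qquad
 F_{jk}=-2\im\mathsf S_{jk}=\av{2\re\beta\wedge\im\beta}_{jk}.
\end{equation}
With
$Y=\nabla e+4e\nabla\bh+2\re\bigl((\bar\bb\cdot\nabla)\bb-\bar\bb\dv\bb\bigr)$,
\begin{equation}\label{eq:evolution}
 \partial_\sigma e=\dv Y-2\bigl(e^2-|q|^2-|F|^2\bigr)\le\dv Y-2\DD+C .
\end{equation}
\end{lemma}

\begin{proof}
Note that $\bw\bb=G_\sigma*(wb)$ and $\nabla\bw=\bw(\bb+\bar\bb)$.
Convolving Lemma~\ref{lem:psi}(iii) gives
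\[
 \dv\bb+|\bb|^2+\bb\cdot\bb=\av{|b|^2+b\cdot b}+O(\sigma^2),
\]
which is the formula for $q$. Likewise, convolving
\[
 \partial_j(wb_k)-\partial_k(wb_j)=w(b_k\bar b_j-b_j\bar b_k)
\]
gives $\partial_j\bb_k-\partial_k\bb_j=\mathsf S_{kj}-\mathsf S_{jk}$.
This is the formula for $F$.

For a fixed function $f$, both $\bw$ and $\bw\av f$ solve the heat
equation. Thus $\av f$ is annihilated by
$\partial_\sigma-\Delta-4\nabla\bh\cdot\nabla$. Applying this to $b$ and
$|b|^2$, we obtain
\[
 \partial_\sigma e=\Delta e+4\nabla\bh\cdot\nabla e+2|\nabla\bb|^2 .
\]
Now
\begin{align*}
 |\nabla\bb|^2&=|\dv\bb|^2+|F|^2
 +\dv\re\bigl((\bar\bb\cdot\nabla)\bb-\bar\bb\dv\bb\bigr),\\
 4\nabla\bh\cdot\nabla e&=\dv(4e\nabla\bh)-4e\re\dv\bb .
\end{align*}
Since $|\dv\bb|^2-2e\re\dv\bb=|q|^2-e^2$, the equality in
\eqref{eq:evolution} follows. The inequality follows from \eqref{eq:q-F}
and $e\le C/\sigma$.
\end{proof}

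\section{Comparison with random zero sets}\label{sec:comparison}

Let $X(\rho)$ be the left side of \eqref{eq:tilt}, with $r$ replaced by
$\rho$ and $B_1$ by $B_8$. It is bounded by \eqref{eq:ahlfors}.
Approximating $\omega$ in $L^2(\mu)$ by continuous functions shows that
$X(\rho)\to0$ as $\rho\downarrow0$. In the sums below, $t\le1/2$ and
$\rho\le16$ run over powers of two. Put
\begin{equation}\label{eq:R}
 H(t)=1+\sum_{\rho\ge t}\frac{X(\rho)}\rho,\qquad
 \RR(r)=\sum_t\Bigl(\frac t{t+r}\Bigr)^{3/2}H(t).
\end{equation}
Then $tH(t)\to0$ as $t\downarrow0$, and $\RR(r)\ge c\log(1/r)$.

\subsection{Bilinear errors and the initial energy}

Let $\KK_*(x)$ be the infimum of $\KK(x)$ over $\omega_0$.

\begin{lemma}[Bilinear errors]\label{lem:errors}
On $B_4\setminus\Sigma$,
\begin{equation}\label{eq:errors}
 |q|\le\frac{C\KK_*}D,\qquad |\bb_k\mathsf S_{kj}|\le\frac{C\KK_*}{D^2},
\end{equation}
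and
\begin{equation}\label{eq:K-integral}
 \int_{B_4\cap\{t\le\delta<2t\}}\KK_*\,dx\le Ct^2H(t).
\end{equation}
As $\sigma\downarrow0$, one has $\bb\to b$ and $\sqrt e\to0$ in $L^1(B_4)$,
and $e\,dx\rightharpoonup2\pi\mu$ as measures in $B_4$.
\end{lemma}

\begin{proof}
Fix $\omega_0$. Since $G_{2\sigma}*|\cdot|^{1-n}\le C|\cdot|^{1-n}$,
estimate \eqref{eq:p-upper} gives
\[
 \int_{B_5}\delta^{-a}\KK\,dp\le CD^{-a}\KK(x),\qquad
 \int_{B_5}\delta^{-a}\,dp\le CD^{-a}\qquad(a=0,1,2).
\]
We have
\[
 \av{\beta\cdot\beta}=\av{b\cdot b}-\bb\cdot\bb,\qquad
 \bb_k\mathsf S_{kj}=\av{(\bb\cdot b)\bar b_j}-(\bb\cdot\bb)\bar\bb_j .
\]
Write each $\bb$ as an integral against $p$. Apply \eqref{eq:bilinear} on
$B_5$ and \eqref{eq:tail} outside. This proves \eqref{eq:errors}.

Estimate \eqref{eq:K-integral} is clear for $t=1/2$. For smaller $t$,
take $\omega_0=\omega(z')$ and average over $z'\in B_{3t}(x)$. This ball has
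$\mu$-measure at least $ct^m$, so
\[
 \KK_*(x)\le1+Ct^{-m}\int_{B_{3t}(x)}\int_{B_8}
 \frac{|\omega(z)-\omega(z')|^2}{(t+|z-z'|)^{n-1}}\,d\mu(z)\,d\mu(z').
\]
Integrate in $x$, use \eqref{eq:volume} for the first term, and split the
second according to the dyadic size of $|z-z'|$.

The convergence of $\bb$ and $\sqrt e$ holds pointwise off $\Sigma$, and
both are dominated by $C/\delta$. For fixed $K>1$,
\[
 \int_{B_4\cap\{\delta>K\ell\}}|q|\le\int_{B_4\cap\{\delta>K\ell\}}(e+C\sigma^2)
 \le CK^{-2}+C\sigma^2,
\]
while
\[
 \int_{B_4\cap\{\delta\le K\ell\}}|q|\le\frac C\ell\sum_{t\le K\ell}t^2H(t)\longrightarrow0 .
\]
Thus $q\to0$ in $L^1(B_4)$. It follows that $e=\dv\bb-q$ converges in
distributions to $\dv b=2\pi\mu$. Since $e\ge0$, it converges as a measure.
\end{proof}

\subsection{Averaging with variable variance}

For a nowhere vanishing $C^1$ map $\Phi$ into a complex Hilbert space, define
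\[
 b[\Phi]=\frac{(\nabla\Phi,\Phi)}{|\Phi|^2},\qquad
 e[\Phi]=\frac{|\nabla\Phi|^2}{|\Phi|^2}-|b[\Phi]|^2 .
\]
The second quantity is the Fubini--Study energy density of the associated
map into projective space.

Fix a cutoff $\eta=\eta_0^2$, where $\eta_0\in C_c^\infty(B_3,[0,1])$ equals
one on $B_2$. For $0<\sigma_0\le r^2\le1/64$, set
\[
 \sigma(x)=\sigma_0+r^2\eta(x)^2,\qquad
 \widetilde\Psi(x)=\bigl(z\mapsto\Psi(x+\sqrt{2\sigma(x)}\,z)\bigr)\in L^2(\gamma),
\]
where $\gamma$ is the standard Gaussian measure on $\R^n$. The map
$\widetilde\Psi$ is of class $C^1$ and has no zeros. Outside $B_3$, the
quantities $b[\widetilde\Psi]$ and $e[\widetilde\Psi]$ equal
$\bb(\cdot,\sigma_0)$ and $e(\cdot,\sigma_0)$.

\begin{lemma}[Cost of localization]\label{lem:localization}
One has
\[
 \int_{B_3}\bigl(e[\widetilde\Psi]-e(x,\sigma_0)\bigr)\,dx
 +2\int_{\sigma_0}^{r^2}\int_{B_2}\DD\,dx\,d\sigma\le Cr^2\RR(r).
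\]
\end{lemma}

\begin{proof}
\textit{Step 1: the energy of the localized map.}
Unless stated otherwise, all averages are evaluated at $(x,\sigma(x))$.
With $y=x+\sqrt{2\sigma}z$, the logarithmic derivative of $\widetilde\Psi$
in the direction $x_j$ is
\[
 b_j(y)+\kappa(y)\,\partial_j\sigma,\qquad
 \kappa(y)=\frac{(y-x)\cdot b(y)}{2\sigma}.
\]
The density $e[\widetilde\Psi]$ is the variance of this vector under $p$.
Hence \eqref{eq:moments} gives
\[
 e[\widetilde\Psi]\le e+2\re\av{\beta_j\bar\kappa}\,\partial_j\sigma
 +C\frac{|\nabla\sigma|^2}{\sigma D^2}.
\]
Integrate \eqref{eq:evolution} from $\sigma_0$ to $\sigma(x)$, and then over
$B_3$. The divergence term contributes $-\int Y\cdot\nabla\sigma$.
Since $\DD\ge0$, the left side of the lemma is at most
\begin{equation}\label{eq:cost}
 \int W\cdot\nabla\sigma+C\int\frac{|\nabla\sigma|^2}{\sigma D^2}+Cr^2,
 \qquad W_j=2\re\av{\beta_j\bar\kappa}-Y_j .
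\end{equation}

\step{Step 2: the structure of the flux.}
For a fixed function $f$, differentiation of the Gaussian gives
\[
 \Bigl\langle\frac{(y-x)_k}{2\sigma}f\Bigr\rangle=\bw^{-1}\partial_k(\bw\av f).
\]
Applying this to $b_j\bar b_k$ and $\bar b_k$, we find
\[
 \av{\beta_j\bar\kappa}=\partial_k\mathsf S_{jk}+2\,\partial_k\bh\,\mathsf S_{jk}
 +\bar\bb_k\partial_k\bb_j .
\]
Since $\dv\bb=e+q$, it follows that
\[
 W_j=\partial_k(2\re\mathsf S_{jk}-e\delta_{jk})
 +4\,\partial_k\bh\re\mathsf S_{kj}-2e\,\partial_j\bh+2\re(\bar\bb_jq).
\]
By \eqref{eq:q-F} and direct differentiation,
\begin{align*}
 4\,\partial_k\bh\re\mathsf S_{kj}&=4\re(\bb_k\mathsf S_{kj})-2\bA_kF_{kj},\\
 \partial_k\bigl(|\bb|^2\delta_{jk}-2\re(\bb_j\bar\bb_k)\bigr)
 &=-2\bA_kF_{kj}-2e\,\partial_j\bh-2\re(\bar\bb_jq).
\end{align*}
Therefore
\begin{equation}\label{eq:flux}
 \begin{gathered}
 W_j=\partial_k\mathsf M_{jk}+4\re\bigl(\bar\bb_jq+\bb_k\mathsf S_{kj}\bigr),\\
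 \mathsf M=(|\bb|^2-e)I+2\re(\mathsf S-\bb\otimes\bar\bb).
 \end{gathered}
\end{equation}

\step{Step 3: the estimates.}
The derivative $\partial_\sigma\av f$ is the covariance of $f$ and
$|y-x|^2/(4\sigma^2)$. Thus \eqref{eq:moments} gives
$|\mathsf M|+\sigma|\partial_\sigma\mathsf M|\le CD^{-2}$. Integration by
parts yields
\[
 \int\partial_k\mathsf M_{jk}\,\partial_j\sigma
 =-\int\bigl(\mathsf M_{jk}\,\partial_{jk}\sigma
 +\partial_\sigma\mathsf M_{jk}\,\partial_j\sigma\,\partial_k\sigma\bigr).
\]
The choice of $\eta$ and the inequality $D\ge\delta+r\eta$ imply
\[
 |\nabla^2\sigma|+\frac{|\nabla\sigma|^2}\sigma\le Cr^2\eta,\qquad
 |\nabla\sigma|\le Cr^2\eta^{3/2},\qquad \frac\eta D\le\frac1{\delta+r}.
\]
By \eqref{eq:errors} and \eqref{eq:flux}, the expression \eqref{eq:cost} is
at most
\[
 Cr^2\int_{B_3}\Bigl(1+\frac1{\delta(\delta+r)}
 +\frac{\KK_*}{\delta^{1/2}(\delta+r)^{3/2}}\Bigr)dx .
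\]
By \eqref{eq:volume}, the first two terms integrate to at most $C\log(1/r)$.
By \eqref{eq:K-integral}, the third integrates to at most $C\RR(r)$.
\end{proof}

\subsection{The area comparison}

\begin{lemma}[Random zero sets]\label{lem:random}
Let $\Phi:U\to\C^N\setminus\{0\}$ be smooth, and put
$f=\sum g_\alpha\Phi_\alpha$, where the $g_\alpha$ are independent standard
complex Gaussian variables. Almost surely, zero is a regular value of $f$.
The oriented zero set $T_f$ then satisfies $d\im(df/f)=2\pi T_f$. Moreover,
\[
 2\pi\,\EE\,\Mass(T_f)\le\int_Ue[\Phi]\,dx,\qquad
 \EE\,\bigl|\nabla f/f-b[\Phi]\bigr|\le C\sqrt{e[\Phi]} .
\]
\end{lemma}

\begin{proof}
The set $\{(x,g):f(x)=0\}$ is a smooth manifold. Sard's theorem for its
projection to $g$ gives the first assertion. The formula for $T_f$ is the
identity $d\im(d\zeta/\zeta)=2\pi\delta_0$ in $\C$, pulled back by $f$.

At a fixed point, write $\nabla f=b[\Phi]f+|\Phi|Z$. The Gaussian vector
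$Z$ is independent of $f(x)$, and $\EE|Z|^2=e[\Phi]$. The variable
$f(x)/|\Phi|$ is a standard complex Gaussian, whose reciprocal is
integrable. This proves the last estimate. The density of $f(x)$ at zero is
$1/(\pi|\Phi|^2)$. The Kac--Rice formula \cite[Chapter~6]{AW}, which here is
the coarea formula on the manifold above, therefore reads
\[
 \EE\,\HH^m(f^{-1}(0))=\frac1\pi\int_U\EE\,|\re Z\wedge\im Z|\,dx .
\]
Finally, $2|\re Z\wedge\im Z|\le|Z|^2$.
\end{proof}

\begin{proposition}[Dissipation bound]\label{prop:dissipation}
For $0<r\le1/8$,
\[
 \int_0^{r^2}\int_{B_2}\DD\,dx\,d\sigma\le Cr^2\RR(r).
\]
\end{proposition}

\begin{proof}
Choose $a\in(3,4)$ with $\mu(\partial B_a)=0$, and put
$V=B_a\setminus\overline{B_3}$. Fix $r$; all limits below are taken as
$\sigma_0\downarrow0$. By Lemma~\ref{lem:errors},
\begin{equation}\label{eq:initial}
 \int_{B_a}e(x,\sigma_0)\,dx\longrightarrow2\pi\mu(B_a).
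\end{equation}
Lemma~\ref{lem:localization} then shows that
$\int_{B_a}e[\widetilde\Psi]$ stays bounded.

Let $\Phi$ consist of the first $N$ Hermite coefficients of
$\widetilde\Psi$. These coefficients are smooth in $x$. As $N\to\infty$, the
expansions converge to $\widetilde\Psi$ in $C^1(\overline{B_a},L^2(\gamma))$.
Choose $N$ so that $\Phi$ has no zeros, and so that $b[\Phi]$ and $e[\Phi]$
are uniformly within $\sigma_0$ of $b[\widetilde\Psi]$ and
$e[\widetilde\Psi]$. Apply Lemma~\ref{lem:random} on $B_a$.
By Lemma~\ref{lem:errors},
\[
 \varepsilon^2:=\sigma_0+\EE\int_V|\im(\nabla f/f)-A|\,dx\longrightarrow0 .
\]
Hence some realization, with zero as a regular value, satisfies
\[
 2\pi\Mass(T_f)+\varepsilon^{-1}\int_V|\im(\nabla f/f)-A|\,dx
 \le\int_{B_a}e[\widetilde\Psi]\,dx+o(1).
\]
These cycles have bounded mass in $B_a$. They converge to $T$ in $V$,
because $dA=2\pi T$. By the Federer--Fleming compactness theorem, any
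sequence of them has a subsequence converging to an integer rectifiable
cycle in $B_a$. The limit differs from $T$ only in $\overline{B_3}$.
Minimality and lower semicontinuity of mass give
\[
 2\pi\mu(B_a)\le\liminf\int_{B_a}e[\widetilde\Psi]\,dx .
\]
Combine this with \eqref{eq:initial} and Lemma~\ref{lem:localization}.
\end{proof}

\section{From dissipation to the tilt estimate}\label{sec:tilt}

\subsection{Approximate normal forms}

For $y,y'\in B_5\setminus\Sigma$, put $v=b(y)-b(y')$. When $v\ne0$, define
the unit vector $\xi(y,y')=\QQ(v)/|v|^2$. For $x_0\in\Sigma\cap B_1$ and
$r\le1/16$, set
\[
 U(x_0,r)=B_r(x_0)\cap\{\delta\ge\theta r\},\qquad
 d\lambda_{x_0,r}=r^{2-2n}|v|^2\,dy\,dy'\quad\text{on }U(x_0,r)^2 .
\]

\begin{lemma}[Nondegeneracy]\label{lem:nondegenerate}
If $\theta=\theta(n,\Lambda)$ is small enough, the total mass of
$\lambda_{x_0,r}$ lies between $c$ and $C$.
\end{lemma}

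\begin{proof}
Write $U=U(x_0,r)$. On $U$ we have $|b|\le C/(\theta r)$, which gives the
upper bound. For small $\theta$, the set $U$ fills half of the ball.
Let $a$ be the mean of $\nabla h$ on $U$. Testing $\Delta h=2\pi\mu$ with a
cutoff gives
\[
 cr^{n-1}\le\int_{B_r(x_0)}|\nabla h-a|\,dy
 \le\int_U|\nabla h-a|\,dy+C\theta r^{n-1}.
\]
The last step uses \eqref{eq:volume} and $|a|\le C/(\theta r)$; these
constants do not depend on $\theta$. Choose $\theta$ to absorb the last
term, and apply Cauchy--Schwarz.
\end{proof}

Fix this $\theta$. Let $\Xi(x_0,r)$ be the mean of $\xi$ with respect to
$\lambda_{x_0,r}$, and put
\[
 \mathfrak d(x_0,r)=r^{2-n}\int_{r^2}^{2r^2}\int_{B_r(x_0)}\DD\,dx\,d\sigma .
\]
Fubini's theorem, \eqref{eq:ahlfors}, and
Proposition~\ref{prop:dissipation} give
\begin{equation}\label{eq:d-integral}
 \int_{B_1}\mathfrak d(x_0,r)\,d\mu(x_0)\le Cr^2\RR(r).
\end{equation}

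\begin{lemma}[Neighboring scales]\label{lem:neighbors}
If $x_0,x_1\in\Sigma\cap B_1$, $|x_1-x_0|<r$, and $r_1\in\{r/2,r\}$, then
\[
 |\Xi(x_1,r_1)-\Xi(x_0,r)|^2\le C\,\mathfrak d(x_0,r).
\]
For $\mu$-almost every $x_0\in B_1$, one has
$\Xi(x_0,r)\to(0,\omega(x_0))$ as $r\downarrow0$.
\end{lemma}

\begin{proof}
Take $x\in B_r(x_0)$ and $r^2\le\sigma\le2r^2$. Extend the definitions of
$v$ and $\xi$ to all pairs where $\Psi\ne0$, and consider
$d\lambda=\frac12|v|^2\,p(dy)\,p(dy')$. This measure has mass $e$. Since
$\QQ$ is quadratic, the $\lambda$-mean of $\xi$ is
$\xi_*=\av{\QQ(\beta)}/e$. As $|\xi|=1$,
\[
 \int|\xi-\xi_*|^2\,d\lambda=e\,(1-|\xi_*|^2)=\DD/e .
\]
The set $U(x_1,r_1)$ lies in $B_{4\ell}(x)$, and $\delta\ge cD$ on it.
Thus \eqref{eq:p-lower} gives $\lambda_{x_1,r_1}\le Cr^2\lambda$.
Lemma~\ref{lem:nondegenerate} now yields $e\ge cr^{-2}$ and
\[
 |\Xi(x_1,r_1)-\xi_*|^2\le Cr^2\DD/e\le Cr^4\DD(x,\sigma).
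\]
The same bound holds for $\Xi(x_0,r)$. Use the triangle inequality and
average over $(x,\sigma)$.

Next let $x_0$ be a Lebesgue point of $\omega$ with respect to $\mu$.
The tensor $\bar\nu\otimes\nu$ is a Lipschitz function of $\omega$.
By \eqref{eq:representation}, uniformly for $y\in U(x_0,r)$,
\[
 \dist\bigl(b(y),\C\nu(x_0)\bigr)\le C+C\int_{B_8}
 \frac{|\omega(z)-\omega(x_0)|}{(r+|z-x_0|)^{n-1}}\,d\mu(z)=o(1/r).
\]
On the line $\C\nu(x_0)$ one has $\QQ(v)=|v|^2(0,\omega(x_0))$.
Since $|v|\le C/r$, it follows that
\[
 r^2\bigl|\QQ(v)-|v|^2(0,\omega(x_0))\bigr|\longrightarrow0
\]
uniformly on $U(x_0,r)^2$. Lemma~\ref{lem:nondegenerate} gives the limit.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:tilt}]
Suppose that $r^2\RR(r)\le C\Upsilon(r)$ for all the currents under
consideration, where $\Upsilon(r)$ is one of $r$, $r^{3/2}$, and
$r^2\log(1/r)$. Lemma~\ref{lem:neighbors} and \eqref{eq:d-integral} give
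\[
 \|(0,\omega)-\Xi(\cdot,r)\|_{L^2(B_1,\mu)}
 \le C\sum_{k\ge0}\Upsilon(2^{-k}r)^{1/2}\le C\Upsilon(r)^{1/2}.
\]
For $|x-y|<r$, compare $\omega(x)$ and $\omega(y)$ through $\Xi(x,r)$ and
$\Xi(y,r)$. By Lemma~\ref{lem:neighbors}, \eqref{eq:ahlfors}, and
\eqref{eq:d-integral}, the left side of \eqref{eq:tilt} is at most
$C\Upsilon(r)$. After scaling and covering, $X(r)\le C\Upsilon(r)$ for
$r\le1/2$.

It remains to insert bounds for $X$ in \eqref{eq:R}. Summing geometric
series gives
\[
 \begin{array}{lclcl}
 X(\rho)\le C&\Longrightarrow&H(t)\le Ct^{-1}&\Longrightarrow&r^2\RR(r)\le Cr,\\[2pt]
 X(\rho)\le C\rho^{1/2}&\Longrightarrow&H(t)\le Ct^{-1/2}&\Longrightarrow&r^2\RR(r)\le Cr^{3/2},\\[2pt]
 X(\rho)\le C\rho^{3/2}&\Longrightarrow&H(t)\le C&\Longrightarrow&r^2\RR(r)\le Cr^2\log(1/r).
 \end{array}
\]
The first hypothesis always holds. By the previous paragraph, each line
supplies the hypothesis of the next, and the last proves the theorem.
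\end{proof}

\section{Curvature across the singular set}\label{sec:curvature}

From now on, the estimates use only stationarity, $d(\omega\mu)=0$, and
Theorem~\ref{thm:tilt}. Fix a smooth nonincreasing function $\phi$ on
$[0,\infty)$, constant near zero and supported in $[0,1)$, with
$\int_{\R^m}\phi(|x|)\,dx=1$. For $r\le1/2$, set
\[
 \phi_r(x)=r^{-m}\phi(|x|/r),\qquad \Theta_r=\phi_r*\mu,\qquad
 E_r(x)=r^{-m}\int_{B_r(x)}|\omega(y)-\omega(x)|^2\,d\mu(y).
\]
As $r\downarrow0$, $\Theta_r(x)$ decreases to the density $\Theta(x)$. The
density is at least one on $\Sigma$ and is an integer $\mu$-almost
everywhere. Theorem~\ref{thm:tilt} gives
\begin{equation}\label{eq:E}
 \int_{B_2}E_r\,d\mu\le Cr^2\log(1/r).
\end{equation}

\subsection{The dimension of the singular set}

\begin{proof}[Proof of Corollary~\ref{cor:main}(ii)]
\textit{Step 1: approximation of the density.}
Write $P^\perp=I-P$ and $k_r(z)=r^{-m-1}|\phi'(|z|/r)|/|z|$. Testing
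\eqref{eq:stationary} with $f(y)\phi_r(y-x)(y-x)$, for $f\in C^1$, gives
\begin{equation}\label{eq:weighted}
 \begin{split}
 r\partial_r\int\phi_r(y-x)f\,d\mu
 ={}&\int k_r(y-x)\,|P^\perp(y)(y-x)|^2f\,d\mu\\
 &+\int\phi_r(y-x)\,(y-x)\cdot\nabla^\top f\,d\mu .
 \end{split}
\end{equation}
Stationarity also gives
\[
 \nabla\Theta_r(x)=\int k_r(y-x)\,P^\perp(y)(y-x)\,d\mu(y).
\]
Since $|P(x)P^\perp(y)|\le C|\omega(x)-\omega(y)|$, Cauchy--Schwarz and
\eqref{eq:weighted} with $f=1$ yield
\[
 |\nabla^\top\Theta_r|^2\le Cr^{-2}E_r\cdot r\partial_r\Theta_r .
\]
Choose intervals $I_j\subset(0,2^{-j})$, bounded away from zero, with
$\int_{I_j}dr/(r\log(1/r))=4^j$. Set
\[
 u_j=4^{-j}\int_{I_j}\Theta_r\,\frac{dr}{r\log(1/r)} .
\]
These functions are smooth and uniformly bounded, and they converge to
$\Theta$ at \emph{every} point of $\Sigma\cap B_2$. Since
$\int_0^{1/2}\partial_r\Theta_r\,dr\le C$, Cauchy--Schwarz and \eqref{eq:E} give
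\[
 \int_{B_2}|\nabla^\top u_j|^2\,d\mu
 \le C16^{-j}\int_{I_j}\int_{B_2}\frac{E_r}{r^2\log^2(1/r)}\,d\mu\,\frac{dr}r
 \le C4^{-j}.
\]
In particular, $g=\sum_j|\nabla^\top u_j|$ belongs to $L^2(B_2,\mu)$.

For an integer $Q$, choose a bump function $\psi$ with $\psi(Q)=1$ that
vanishes at all other integers. Test \eqref{eq:stationary} with $\psi(u_j)V$
and let $j\to\infty$. This shows that the restrictions of $\mu$ to
$\{\Theta=Q\}$ and to $\{\Theta\ne Q\}$ are stationary integral varifolds
in $B_2$.

\step{Step 2: regular points.}
Suppose that $x\in\Sigma\cap B_1$ and
\begin{equation}\label{eq:riesz}
 \int_0^{1/2}s^{-m}\int_{B_s(x)}g\,d\mu\,ds<\infty .
\end{equation}
Put $Q=\Theta(x)$, and take any bump function $0\le\psi\le1$ with
$\psi(Q)=1$. Integrating \eqref{eq:weighted} with $f=\psi(u_j)$ gives
\[
 Q\,\psi(u_j(x))\le\int\phi_r(y-x)\psi(u_j)\,d\mu
 +C\|\psi'\|_\infty\int_0^rs^{-m}\int_{B_s(x)}|\nabla^\top u_j|\,d\mu\,ds .
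\]
The last terms are summable in $j$ by \eqref{eq:riesz}, so they tend to
zero. Let $j\to\infty$, and then shrink the support of $\psi$ to $\{Q\}$.
We obtain
\[
 Q\le\int_{\{\Theta=Q\}}\phi_r(y-x)\,d\mu\qquad\text{for all }r\le1/2 .
\]
Hence $Q$ is an integer, and the restriction of $\mu$ to $\{\Theta\ne Q\}$
has density zero at $x$. A stationary integral varifold has density at least
one on its support, so this restriction vanishes near $x$. Thus $\mu/Q$ is a
stationary integral varifold near $x$, with density one at $x$. Allard's
theorem \cite{Allard} says that the support of such a varifold is a smooth
manifold near $x$.

Finally, let $a>m-2$. Since $g^2\mu$ is a finite measure,
$\int_{B_s(x)}g^2\,d\mu=O(s^a)$ at $\HH^a$-almost every $x$. At such a
point the integrand in \eqref{eq:riesz} is $O(s^{(a-m)/2})$, which is
integrable. Therefore $\HH^a(\Sing(T)\cap B_1)=0$.
\end{proof}

In particular, $\mu(\Sing(T))=0$.

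\subsection{The mollified tangent projection}

Near $\Sigma\cap B_2$, define the smooth matrix-valued function
\[
 P_r=\frac{\phi_r*(P\mu)}{\Theta_r}.
\]
For a smooth ambient function $f$, write $\Delta^\top f=P:\nabla^2f$.

\begin{lemma}[Approximate harmonicity]\label{lem:harmonic}
At $\mu$-almost every $x\in B_2$,
\[
 |P_r-P|^2+r^2|\nabla^\top P_r|^2+r^2|\Delta^\top P_r|\le CE_r .
\]
\end{lemma}

\begin{proof}
Fix $x$ and write $E=E_r(x)\le C$. Use coordinates in which the indices
$i,j$ are tangent and $\alpha,\beta$ are normal at $x$; the index $k$ is
unrestricted. Freeze the matrix $P(x)$ and set
\[
 N=\phi_r*\bigl((P-P(x))\mu\bigr),\qquad\text{so that }P_r=P(x)+N/\Theta_r .
\]
All estimates below are evaluated at $x$. For $a\le2$, we have
$|\nabla^aN|\le Cr^{-a}\sqrt E$ and $|\nabla^a\Theta_r|\le Cr^{-a}$, while
$\Theta_r\ge1$. This proves the first two bounds.

Put $\tau(y)=|\omega(y)-\omega(x)|$. The tangential components of a unit
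normal at $y$ are $O(\tau)$, and so are the normal components of a unit
tangent. Also $P=I+\omega^2$ as matrices. Hence
\begin{equation}\label{eq:quadratic}
 |P_{ij}-\delta_{ij}|+|P_{\alpha\beta}|+|\omega_{ij}|
 +|P_{j\alpha}-\omega_{j\beta}\,\omega_{\beta\alpha}(x)|\le C\tau^2 .
\end{equation}
In particular, the second derivatives of $N_{ij}$ and $N_{\alpha\beta}$ are
$O(E/r^2)$.

Stationarity gives, in a neighborhood of $x$,
\[
 \partial_i\Theta_r=-\partial_kN_{ik},\qquad
 \partial_iN_{i\alpha}=-\partial_\beta N_{\alpha\beta}.
\]
The first identity implies
$r|\nabla^\top\Theta_r|+r^2|\Delta^\top\Theta_r|\le C\sqrt E$. The second
implies $\partial_j\partial_iN_{i\alpha}=O(E/r^2)$. Next, $d(\omega\mu)=0$
gives
\[
 \partial_i(\omega_{j\beta}\mu)-\partial_j(\omega_{i\beta}\mu)
 =-\partial_\beta(\omega_{ij}\mu).
\]
Convolving this with $\partial_i\phi_r$ and using \eqref{eq:quadratic}, we get
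\[
 \partial_i(\partial_iN_{j\alpha}-\partial_jN_{i\alpha})=O(E/r^2).
\]
Thus $\Delta^\top N=O(E/r^2)$. Every other term in $\Delta^\top(N/\Theta_r)$
contains one factor from $N$ and a tangential derivative of $\Theta_r$. Each
such term is also $O(E/r^2)$.
\end{proof}

\begin{proposition}[Summable increments]\label{prop:increments}
For $1\le p<2$ there is $\kappa=\kappa(p)>0$ such that
\[
 \|\nabla^\top(P_r-P_{r/2})\|_{L^p(B_1,\mu)}\le C_pr^\kappa\qquad(0<r\le1/4).
\]
\end{proposition}

\begin{proof}
Let $f$ be an entry of $P_r-P_{r/2}$, and put $L=\log(1/r)$.
Lemma~\ref{lem:harmonic} and \eqref{eq:E} give
\begin{equation}\label{eq:f-bounds}
 \int_{B_2}\bigl(r^{-2}f^2+|\nabla^\top f|^2+|\Delta^\top f|\bigr)\,d\mu\le CL .
\end{equation}
Choose a smooth nondecreasing function $\psi$ with $|\psi|\le2\sqrt r$ and
$\psi'=1$ on $[-\sqrt r,\sqrt r]$. Let $\zeta\in C_c^\infty(B_2)$ be a cutoff
equal to one on $B_1$. Testing \eqref{eq:stationary} with
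$\zeta\psi(f)\nabla f$ gives
\[
 \int_{B_1\cap\{|f|\le\sqrt r\}}|\nabla^\top f|^2\,d\mu
 \le C\sqrt r\int_{B_2}\bigl(|\Delta^\top f|+|\nabla^\top f|\bigr)\,d\mu
 \le C\sqrt r\,L .
\]
By \eqref{eq:f-bounds}, the set $B_1\cap\{|f|>\sqrt r\}$ has $\mu$-measure at
most $CrL$. H\"older's inequality on the two sets yields
\[
 \|\nabla^\top f\|_{L^p(B_1,\mu)}
 \le Cr^{1/4}L^{1/2}+CL^{1/2}(rL)^{1/p-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curvature}]
By Proposition~\ref{prop:increments}, $\nabla^\top P_r$ converges in
$L^p(B_1,\mu)$ along dyadic $r\downarrow0$, for every $p<2$. Also $P_r\to P$
in $L^2(B_1,\mu)$. On the smooth manifold $\Reg(T)$, which has full measure,
the limit must therefore be the classical derivative $\nabla^\top P$.
There $|\nabla^\top P|^2=2|\II|^2$. For dyadic $r$ we have shown that
\begin{equation}\label{eq:splitting}
 \|\nabla^\top P-\nabla^\top P_r\|_{L^p(B_1,\mu)}\le C_pr^{\kappa(p)},\qquad
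 \int_{B_1}|\nabla^\top P_r|^2\,d\mu\le C\log(1/r).
\end{equation}
This proves the $L^p$ bound. Moreover,
\[
 \min\{|\II|,t\}^2\le2|\nabla^\top P_r|^2+2t\,|\nabla^\top P-\nabla^\top P_r| .
\]
Choose a dyadic $r$ with $r^{\kappa(1)}\simeq1/t$ and integrate. This gives
\eqref{eq:main}.

Finally, stationarity gives $\int\nabla^\top[\varphi(x,P_r(x))]\,d\mu=0$.
Expand by the chain rule and let $r\downarrow0$, using \eqref{eq:splitting}
with $p=1$. This proves \eqref{eq:hutchinson}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}(i)]
We may assume that $\zeta\ge0$. A convergent sequence of area-minimizing
currents with bounded masses also converges locally as varifolds
\cite[\S34]{Simon}, and the supports converge by \eqref{eq:ahlfors}.
For fixed $r$, the functions $P_r$ associated with $T_j$ therefore converge
smoothly near $\Sigma\cap\overline{B_1}$. It follows that the integrals of
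$\zeta|\nabla^\top P_r|^p$ converge. The first estimate in
\eqref{eq:splitting} is uniform in $j$, so we may let $r\downarrow0$.
\end{proof}

\end{document}
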